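\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the resolution into solitary waves of solutions\\ to evolution equations of Whitham type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove soliton resolution in the supercritical region for a class of equations
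$$u_t+(Lu+u^2)_x=0$$
containing the Whitham equation. Every momentum-dissipating weak solution whose initial datum is small in $L^2(\R)$ converges, in $L^2(\sigma t,\infty)$ for each supercritical speed $\sigma$, to a sum of solitary waves. The smallness condition is independent of $\sigma$. No bound on the number of waves is imposed, no regularity or decay is assumed, and the solution may break. We also show that a small localised disturbance of positive mass always emits a solitary wave, and that no localised disturbance of positive mass, whatever its size, disperses completely.
\end{abstract}

\section{Introduction}

The subject of this paper is the behaviour as $t\to\infty$ of real solutions to
\begin{equation}\label{eq}
u_t+(Lu+u^2)_x=0,\qquad Lu=K*u,\qquad x\in\R .
\end{equation}
The principal example is Whitham's model for water waves \cite{Wh}, in which $L$ has the symbol $(\tanh k/k)^{1/2}$. Ehrnstr\"om, Groves \& Wahl\'en \cite{EGW} found its small solitary waves and showed that they form a stable set for as long as the solution stays in a ball of $H^1(\R)$. Spectral stability was proved by Stefanov \& Wright \cite{SW}, and large solitary waves were constructed in \cite{TWW,ENW}. Solutions can however break (Hur \cite{Hur}).

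Solitary waves are of interest because general disturbances are expected to split into them. For the Whitham equation this expectation was formulated and studied numerically by Klein, Linares, Pilod \& Saut \cite{KLPS}, who also justified the Korteweg--de Vries (KdV) approximation on bounded intervals of the slow time. Resolution theorems are known for integrable equations, such as the KdV equation (Eckhaus \& Schuur \cite{ES}) and the Benjamin--Ono equation (Gassot, G\'erard \& Miller \cite{GGM}). For non-integrable long-wave models the literature known to us treats solutions close to one solitary wave or to a separated sum of them \cite{PW,MM,MMT,Miz,Fr}. Here we treat all small data.

\medskip\noindent{\bf Assumptions}{\it
\begin{itemize}
\item[(A1)] The kernel $K$ is even and integrable. It is continuously differentiable on $(0,\infty)$, where $0\le -K'(s)\le Cs^{-3/2}e^{-\varsigma s}$ for some $\varsigma>0$.
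\item[(A2)] It is normalised so that $\int K\,ds=1$ and $\int s^2K\,ds=\frac13$.
\end{itemize}}
\noindent The Whitham kernel has these properties \cite[\S2]{EW}, and after scaling so does the Fornberg--Whitham kernel $\frac12e^{-|s|}$. Linear waves have speed at most $1$, and larger speeds are called \emph{supercritical}.

For smooth $u$ one has $2uLu_x=B(u)_x$, where
$$B(u)(x)=-2\iint_{y'<x<y}K'(y-y')u(y)u(y')\,dy\,dy'.$$
An \emph{admissible solution} is a weakly continuous map $u:[0,\infty)\to L^2(\R)$ which lies in $L^4((0,T)\times\R)$ for each $T$, obeys $\|u(t)\|_{L^2}\le\|u(0)\|_{L^2}$, and satisfies \eqref{eq} and
\begin{equation}\label{entropy}
(u^2)_t+\big(\tfrac43u^3+B(u)\big)_x\le0
\end{equation}
in the sense of distributions. Such a solution exists for every initial datum in $L^2(\R)$ (see the appendix). Our results apply to all of them, so uniqueness is not needed.

The long-wave change of variables
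\begin{equation}\label{scaling}
u(t,x)=\tfrac16\eps^2u^\eps\big(\tfrac16\eps^3t,\eps(x-t)\big)
\end{equation}
formally leads, as $\eps\to0$, to the KdV equation
\begin{equation}\label{kdv}
q_t+(q_{xx}+q^2)_x=0 .
\end{equation}
Its soliton $S(x-t)$, where $S(x)=\frac32\sech^2(\frac x2)$, generates a family of solitary waves $\Phi_\nu(x-\nu t)$ of \eqref{eq} with $\nu=1+\frac16\eps^2$ (Lemma \ref{waves}). We measure the eventual amplitude of a solution by
$$a(u)=\limsup_{t\to\infty}\ \sup_{x\in\R}\|u(t)\|_{L^2(x,x+1)}\le\|u(0)\|_{L^2}.$$

\begin{theorem}[Resolution]\label{main}
For each $\mu>0$ there exists $a_\star>0$ with the following property. Let $u$ be an admissible solution with $\|u(0)\|_{L^2}\le\mu$ and $a(u)\le a_\star$. There are a finite (possibly empty) or infinite sequence of speeds $\nu_1\ge\nu_2\ge\dots>1$ and functions $x_j(t)$ such that
$$\sum_j\|\Phi_{\nu_j}\|_{L^2}^2\le\|u(0)\|_{L^2}^2,\qquad \frac{x_j(t)}t\to\nu_j,\qquad x_j(t)-x_{j+1}(t)\to\infty,$$
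and for every $\sigma>1$
\begin{equation}\label{resolution}
\lim_{t\to\infty}\Big\|u(t)-\sum_{\nu_j\ge\sigma}\Phi_{\nu_j}(\cdot-x_j(t))\Big\|_{L^2(\sigma t,\infty)}=0 .
\end{equation}
In particular these conclusions hold for every admissible solution whose initial datum is sufficiently small in $L^2(\R)$.
\end{theorem}

The sum in \eqref{resolution} is finite because $\|\Phi_\nu\|_{L^2}^2$ is comparable to $(\nu-1)^{3/2}$. Since $\|u^\eps\|_{L^2}^2=36\eps^{-3}\|u\|_{L^2}^2$, small data for \eqref{eq} include long-wave scalings of arbitrarily large data for \eqref{kdv}. We do not describe the region $x\le(1+o(1))t$, and we do not prove resolution for solutions whose amplitude stays large.

\begin{theorem}[Emergence]\label{emergence}
Let $u$ be an admissible solution. Suppose that $u(0)$ is integrable, vanishes on a right half-line and satisfies $\int u(0)\,dx>0$. Under the hypotheses of Theorem \ref{main} the sequence $\{\nu_j\}$ is non-empty. Consequently $a(u)>0$, whatever the size of $u(0)$.
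\end{theorem}

The KdV approximation holds only for a finite slow time. Moreover the rescaled norm $\|u^\eps\|_{L^2}$ is unbounded on the scales of the slower waves. We overcome these obstacles by removing the waves one at a time from the front, with estimates that require no control of the rescaled momentum far behind it. There are four steps.

In Section \ref{sec:weighted} we derive weighted momentum estimates for weak solutions. They show that a bound ahead of the front implies local bounds behind it, and hence compactness in the long-wave limit. In Section \ref{sec:kdv} we prove a rigidity theorem for KdV solutions which decay only to the right. In Section \ref{sec:leading} we show that a solitary wave at the front is accelerated by whatever follows it at a distance. Finally, in Section \ref{sec:extraction} we identify the fastest speed at which the front can move. Rigidity produces a solitary wave with nearly this speed. That wave cannot slow down, and a second use of rigidity shows that nothing catches it. Theorem \ref{emergence} is deduced in Section \ref{sec:consequences}.

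Several ideas are borrowed. One-sided weights go back to Kato \cite{Kato}, and their combination with rigidity theorems to Martel \& Merle \cite{MM}. We use the linear stability theorem of Pego \& Weinstein \cite{PW}, Tartar's interaction identity as employed by Golse \& Perthame \cite{GP}, and the test-function method of Mitidieri \& Pohozaev \cite{MP}. Section \ref{sec:kdv} draws on Marchenko's theory of reflectionless potentials \cite{Mar} and on the use of the diagonal Green function by Killip \& Vi\c{s}an \cite{KV}.

\section{Preliminaries}

\subsection*{The equation in long-wave variables}

We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of $L^2(\R)$, and call $\int_\Omega u^2$ the \emph{momentum} in $\Omega$. All solutions satisfy $\|u(0)\|\le\mu$. Unless otherwise indicated, constants depend only on $K$ and $\mu$, and $\eps$ is small.

Put $\omega(s)=|s|^{-3/4}e^{-\varsigma|s|/2}$. By (A1) and the inequality $(r+s)^{-3/2}\le(rs)^{-3/4}$,
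\begin{equation}\label{Bbound}
K\le C\omega,\qquad |B(u)|\le C(\omega*|u|)^2 .
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, convolution with $\omega$ maps $L^2$ into $L^2\cap L^4$. The flux in \eqref{entropy} is therefore integrable over $(0,T)\times\R$, so that
\begin{equation}\label{tight}
\lim_{z\to\infty}\ \sup_{t\le T}\int_{x>z}u^2\,dx=0\qquad\text{for each }T.
\end{equation}
We call $t$ \emph{regular} if it is a Lebesgue point of $u:[0,\infty)\to L^2(\R)$. Almost all times are regular, and so is $t=0$.

Working \emph{at scale $\eps$} means using the variables \eqref{scaling}, and we then usually drop the superscript. Let $L_\eps,B_\eps$ correspond to the kernel $K_\eps=\eps^{-1}K(\cdot/\eps)$, and set
$$\M=6\eps^{-2}(1-L_\eps),\qquad \mathcal B(v)=6\eps^{-2}(B_\eps(v)-v^2).$$
Equation \eqref{eq} becomes $u_t+(u^2-\M u)_x=0$. The formula
$$\M f(x)=3\eps^{-2}\int K(s)\big(2f(x)-f(x+\eps s)-f(x-\eps s)\big)\,ds$$
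shows that, in exponentially weighted norms, $\M f$ is controlled by $f''$ and converges to $-f''$ as $\eps\to0$.

Let $b$ be a locally Lipschitz function of $t$ with values in $H^2(\R)$, and let $R_b=b_t+(b^2-\M b)_x$. Testing the equation with multiples of $b$, one finds that $v=u-b$ satisfies
\begin{align}
v_t+(v^2+2bv-\M v)_x&=-R_b,\label{v1}\\
(v^2)_t+J_x&\le-2b_xv^2-2R_bv,\qquad J=\tfrac43v^3+2bv^2+\mathcal B(v).\label{v2}
\end{align}
We set $E_b=\int\{(|b|+|b_x|)v^2+|R_bv|\}\,dx$, and use only functions $b$ for which
\begin{equation}\label{standing}
\eps^{3/2}\|v\|+\eps^2\|b\|_\infty\le C,\qquad\|R_b\|_\infty\le1 .
\end{equation}

\subsection*{Solitary waves and trains}

Let $Z$ be the algebra of even functions $\phi$ with $\cosh(0.9x)\phi\in H^4(\R)$, and put $\tilde S=S+\frac12xS'$.

\begin{lemma}\label{waves}
For $(\eps,c)$ near $(0,1)$ the equation $(c+\M)\phi=\phi^2$ has a unique solution $\phi_c$ near $S$ in $Z$. It is smooth in $c$, and $(\phi_c,\partial_c\phi_c)\to(S,\tilde S)$ in $Z^2$ as $(\eps,c)\to(0,1)$. There are $\lambda=\lambda(\eps,c)\in(0.99,1.01)$ and a constant $x_\star$ such that
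\begin{equation}\label{tails}
C^{-1}e^{-\lambda|x|}\le\phi_c\le Ce^{-\lambda|x|},\qquad|\phi_c'|\le C\phi_c,\qquad\phi_c'\ge\tfrac12\phi_c\ \text{ for }x\le-x_\star .
\end{equation}
\end{lemma}
\begin{proof}
Consider the symbol $\M(k)$ in the strip $|\im k|\le\frac32$. It equals $k^2(1+O(|\eps k|^2))$ for small $|\eps k|$. Elsewhere its real part is at least $C^{-1}\eps^{-2}$, because $K$ is an even probability density. Hence $c+\M(k)$ has exactly two zeros $\pm i\lambda$ in the strip, and $(c+\M(k))^{-1}\to(c+k^2)^{-1}$ uniformly on the lines $|\im k|=0.9$ and $|\im k|=\frac32$.

The operator $1-2(1-\partial_x^2)^{-1}S$ is a compact perturbation of the identity on $Z$. It is injective, since the only decaying solutions of $f''=f-2Sf$ are multiples of the odd function $S'$. The implicit-function theorem therefore applies to $\phi=(c+\M)^{-1}\phi^2$. Moving the Fourier contour in this formula to $\im k=\frac32$ gives $\phi_c=p_\star e^{-\lambda x}+O(e^{-3x/2})$ for $x>0$, together with the differentiated expansion. Here $(p_\star,\lambda)\to(6,1)$, and \eqref{tails} follows.
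\end{proof}

In the original variables $\phi_c$ is the wave $\Phi_\nu$ with $\nu=1+\frac16\eps^2c$. This definition is consistent by uniqueness.

A \emph{train of length $k\ge0$} for $u$ is a sum $b=\sum_{j\le k}b_j$, defined for large $t$, where $b_j=\Phi_{\nu_j(t)}(x-x_j(t))$ in the original variables. We require that its parameters are Lipschitz and that, with \emph{remainder} $r=u-b$,
\begin{itemize}
\item[(T1)] $\nu_j(t)$ tends to a limit $\nu_j>1$, $x_j-x_{j+1}\to\infty$ and (if $k\ge1$) $\int_{x>x_k}r^2\,dx\to0$;
\item[(T2)] the following function is integrable and tends to zero:
$$\mathfrak e(t)=\int br^2\,dx+\sum_j\big(|\dot\nu_j(t)|+|\dot x_j-\nu_j(t)|^2\big)+\sum_{j<i}\int b_jb_i^2\,dx .$$
\end{itemize}
The residual $R_b$ is the sum of the terms $\dot\nu_j\partial_\nu\Phi$, $-(\dot x_j-\nu_j(t))\partial_xb_j$ and $2(b_jb_i)_x$ for $j<i$. By \eqref{tails} and Young's inequality,
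\begin{equation}\label{Rb}
|b_x|\le C_bb,\qquad\int|R_bf|\,dx\le C_b\Big(\mathfrak e\,(1+\|f\|)+\int bf^2\,dx\Big),\qquad f\in L^2(\R).
\end{equation}
Thus $E_b\le C_b\mathfrak e$. Furthermore $R_b\to0$ in $L^2\cap L^\infty$, $br\to0$ in $L^2$, and
\begin{equation}\label{bessel}
\|u(t)\|^2=\sum_{j\le k}\|\Phi_{\nu_j}\|^2+\|r(t)\|^2+o(1),\qquad a(r)\le a(u).
\end{equation}

\subsection*{Additional notation}

Given a train, a time $\tau$ is \emph{late} at scale $\eps$ if, at that scale and for $t\ge\tau$, condition \eqref{standing} holds and
$$\|R_b\|+\|R_b\|_\infty+\|br\|\le\eps,\qquad\int_\tau^\infty E_b\,dt\le\eps e^{-\alpha/\eps},\qquad\text{where }\alpha:=\tfrac{11}{10}.$$
One more requirement is added after Lemma \ref{background}. All sufficiently large times are late. For the empty train $b=0$ every time is late at every small scale.

\section{Weighted momentum estimates}\label{sec:weighted}

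\subsection*{The basic inequality}

For $0<\beta\le\alpha$ choose a smooth function $g_\beta$ with
$$g_\beta(x)=\beta x\ \text{ for }x\le0,\qquad-\tfrac1{10}\le g_\beta''\le0,\qquad|g_\beta'''|\le C,\qquad g_\beta'=-\tfrac12\ \text{ for large }x.$$
For $A\ge0$ define
$$\theta(x)^2=e^{\beta A+g_\beta(x-A)},\qquad\psi(x)=\int_{-\infty}^x\theta^2 .$$
Then $\theta^2\le\alpha\psi$ and $\min(e^{\beta x},e^{-x/2})\le\theta^2\le e^{\beta x}$. The weight $\psi$ is comparable to $\min(e^{\beta x},e^{\beta A})$, uniformly in $A$. We also write
$$\|w\|_\eps^2=\int\big(1+\min(k^2,\eps^{-2})\big)|\hat w|^2\,dk,\qquad\rho=\tfrac1{2\eps}\mathbf 1_{[-\eps,\eps]},\qquad n=\rho*v^2 .$$

The dispersion is too weak to control the cubic term in \eqref{v2}. The next lemma replaces that term by an averaged one.

\begin{lemma}\label{basic}
Let $z$ be Lipschitz with $\frac12\le\dot z\le2$, and evaluate $\theta,\psi$ at $x-z(t)$. Put $w=\theta v$ and $\N=\int\theta^2n^{3/2}dx$. For regular $t_1$ and all $t_2>t_1$,
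\begin{multline}\label{master}
\int\psi v^2\,dx\Big|_{t_2}+C^{-1}\int_{t_1}^{t_2}\|w\|_\eps^2\,dt\le(1+C\eps)\int\psi v^2\,dx\Big|_{t_1}\\
+C\int_{t_1}^{t_2}\Big(\N+\int\psi\big\{(|b|+|b_x|)v^2+|R_bv|\big\}\,dx\Big)dt .
\end{multline}
This remains true with $\N$ replaced by $\|w\|^{2/3}(\int\theta v^2dx)^{4/3}$ or by $(\int\theta v^2dx)^2$. The constants do not depend on $\beta$ or $A$.
\end{lemma}
\begin{proof}
Write $\D=\|w\|_\eps^2$ and $\Q=\eps^2\int\theta^2v^4dx$.

\emph{The linear flux.} The function $K^1(s)=-sK'(s)$ is an even probability density with second moment $1$, and
$$\int\theta^2B_\eps(v)\,dx=\iint K^1_\eps(x-y)\,\varrho\,w(x)w(y)\,dx\,dy,\qquad\varrho=\frac{\psi(x)-\psi(y)}{(x-y)\theta(x)\theta(y)} .$$
With $s=x-y$, Taylor's theorem gives $\varrho=1+\frac1{24}s^2(g_\beta'^2-2g_\beta'')+O(|s|^3e^{2|s|})$, and $0\le g_\beta'^2-2g_\beta''\le1.41$. The contribution of $\varrho-1$ to $\int\theta^2\mathcal B(v)$ is therefore at most $0.4\|w\|^2$. Since $\int K^1(s)(1-\cos ks)\,ds\ge C^{-1}\min(k^2,1)$, we obtain
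\begin{equation}\label{linear}
\int\theta^2\big(\mathcal B(v)-\dot zv^2\big)\,dx\le-C^{-1}\D .
\end{equation}

\emph{Auxiliary estimates.} Put $l=\rho*v$, $h=v-l$ and $\tilde v=\omega_\eps*|v|$. Then
$$|l|\le n^{1/2}\le C\eps^{-2},\qquad|l|+|L_\eps h|\le C\tilde v,\qquad\|\theta h\|+\|\theta L_\eps h\|\le C\eps\D^{1/2}.$$
Divide $\R$ into intervals $I_j$ of length $\eps$, and let $m_j^2$ be the mean of $v^2$ on $I_j$. On $I_j$ we have $\frac12m_j^2\le n\le m_{j-1}^2+m_j^2+m_{j+1}^2$. By the Hardy--Littlewood--Sobolev inequality, the $L^4$-mean of $\tilde v$ on $I_j$ is at most $C\sum_ie^{-\varsigma|i-j|/2}m_i$. It follows that
$$\int\theta^2\big\{n^{1/2}(v^2+\tilde v^2)+\eps^2(n^2+\tilde v^4)\big\}\,dx\le C\N .$$
Using $|v|\le|h|+|l|$, \eqref{Bbound} and H\"older's inequality, we find that
\begin{gather}
\int\theta^2|v|^3dx\le C(\D\Q)^{1/2}+C\N,\qquad\int\theta^2|hB_\eps(v)|\,dx\le C(\D\N)^{1/2},\label{aux1}\\
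\int\theta^2v^2|L_\eps h|\,dx\le C\int\theta^2|v|\tilde v(|h|+|L_\eps h|)\,dx\le C\D^{1/2}(\Q\N)^{1/4}.\label{aux2}
\end{gather}

\emph{The corrected weight.} Let $p=\mathfrak k*v$, where $\mathfrak k(s)=\frac12(\sgn s-s/\eps)\mathbf 1_{|s|<\eps}$. Then $p_x=h$ and $|p|\le\eps n^{1/2}$. For a large constant $\Lambda$ set
$$\Psi=\psi-\Lambda\eps^2\theta^2p=(1+O(\Lambda\eps))\psi .$$
We test \eqref{v2} with $\Psi$. This is justified by mollification, because $p_t,v^2\in L^2$, $p_x\in L^4$ and $J\in L^1\cap L^{4/3}$ on bounded time intervals. Equation \eqref{v1} gives
$$p_tv^2+hJ=\tfrac13v^4-\tfrac43lv^3+nv^2+6\eps^{-2}\big(hB_\eps(v)-v^2L_\eps h\big)+2v^2\big(\rho*(bv)-bl\big)-v^2\,\mathfrak k*R_b .$$
The first three terms add up to at least $\frac14v^4-Cn^2$. By \eqref{standing}, the last two are bounded by $C\eps^{-2}n^{1/2}v^2+\eps v^2$. Hence
$$-\Lambda\eps^2\int\theta^2(p_tv^2+hJ)\,dx\le-\tfrac14\Lambda\Q+C\Lambda\big(\N+(\D\N)^{1/2}+\D^{1/2}(\Q\N)^{1/4}+\eps\D\big).$$
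When a derivative falls on $\theta^2$ instead, we obtain
$$\Big|\Lambda\eps^2\int(\theta^2)'p\,(J-\dot zv^2)\,dx\Big|\le C\Lambda\eps\Big(\N+\D+\int\theta^2(|v|^3+|b|v^2)\,dx\Big).$$
The derivatives of $\psi$ contribute \eqref{linear} and $\int\theta^2(\frac43v^3+2bv^2)$. Choose $\Lambda$ so large that the term $C(\D\Q)^{1/2}$ from \eqref{aux1} is absorbed by a fraction of $C^{-1}\D+\frac14\Lambda\Q$, and then take $\eps$ small. Young's inequality gives \eqref{master} for regular $t_2$, and weak lower semicontinuity gives it for all $t_2$.

Finally, splitting $w$ at the wavenumber $\eps^{-1}$ shows that $\rho*w^2\le C\|w\|\|w\|_\eps$. Thus $\N\le C\|w\|^{1/2}\|w\|_\eps^{1/2}\int\theta v^2$, and Young's inequality yields the two variants.
\end{proof}

\subsection*{Estimates ahead of and behind the front}

Define
$$W_A(x)=e^{\alpha\min(x,A)},\qquad Y_A(t,z)=\int W_A(x-z)v(t,x)^2\,dx .$$
We omit the subscript when $A=1/\eps$. The function $Y_A$ is non-increasing in $z$, and $Y_A(t,z-s)\le e^{\alpha s}Y_A(t,z)$ for $s\ge0$. For $0\le s\le A$ the momentum in $x>z+s$ is at most $e^{-\alpha s}Y_A(t,z)$.

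\begin{lemma}\label{decay}
There are constants $\delta_0>0$ and $C_0\ge1$ with the following property. Suppose that $t_1$ is regular and $\int_{x>\Gamma(s)}v(s)^2dx\le\delta_0$ for $s\in[t_1,t]$. Then for all $z\in\R$ and $A\ge0$,
$$Y_A(t,z)\le C_0Y_A\big(t_1,z-\tfrac{t-t_1}2\big)+C\int_{t_1}^te^{\alpha(\Gamma(s)-z+(t-s)/2)}P(s)^2\,ds+Ce^{\alpha A}\int_{t_1}^tE_b\,ds,$$
where $P(s)=\int_{x<\Gamma(s)}e^{\alpha(x-\Gamma(s))/2}v^2dx$. If instead $n\le\delta_0$ on $[t_1,t]\times\R$, the estimate holds with $P=0$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{basic} with $\beta=\alpha$ along the path $s\mapsto z-\frac12(t-s)$. The term $(\int_{x>\Gamma}\theta v^2)^2\le\delta_0\|w\|^2$ is absorbed on the left, and in $x<\Gamma$ we use $\theta(x)\le e^{\alpha x/2}$. In the second case $\N\le C\delta_0^{1/2}\|w\|^2$ is absorbed directly.
\end{proof}

In the rest of this section $v=r$ is the remainder of a train, and we translate $t$ and $x$ freely.

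\begin{lemma}\label{behind}
Suppose that $-2h$ is late and that $\int_{x>0}r^2dx\le C_1$ for $|t|\le2h$. For $0<\beta\le\alpha$ put $y_\beta=\int\min(1,e^{\beta x})r^2dx$. Then, with $A=0$ and $z(t)=t$,
$$\sup_{|t|\le h}y_\beta(t)+\int_{-h}^h\|\theta r\|_\eps^2\,dt\le C(\beta,h,C_1).$$
\end{lemma}
\begin{proof}
Let $\zeta=\sech(\beta x/3)$, and let $\chi(t)\ge0$ be a cut-off supported in $|t|<2h$ and equal to $1$ for $|t|\le\frac32h$. We have $\zeta'\ge C^{-1}\zeta$ for $x\le-1$, and $|\M\zeta'|\le C\zeta$. Testing \eqref{v1} with $\chi^2\zeta$ gives
$$\iint\chi^2\zeta r^2\le C+C\iint\chi\zeta|r|\le C+C\Big(\iint\chi^2\zeta r^2\Big)^{1/2}.$$
Hence $\int_{|t|\le3h/2}y_{\beta/3}\,dt\le C$, and $y_\beta(t_1)\le C$ at some regular $t_1\in[-\frac32h,-h]$. By H\"older's inequality,
$$\|w\|^{2/3}\Big(\int\theta r^2dx\Big)^{4/3}\le Cy_\beta^{1/3}y_{\beta/2}^{4/3}\le Cy_{\beta/3}\,y_\beta^{2/3}.$$
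Lemma \ref{basic} now bounds $\sup_{[t_1,h]}y_\beta+\int_{t_1}^h\|\theta r\|_\eps^2dt$ by $C+C\sup_{[t_1,h]}y_\beta^{2/3}$, which proves the assertion.
\end{proof}

\subsection*{The long-wave limit}

A solution $q$ of \eqref{kdv} on an open time interval $I$ is \emph{right-localised} if $e^{\beta x}q\in C^\infty(I,H^s(\R))$ for all $s$ and all $\beta\in(0,\frac12]$. Its \emph{front} is
$$X(t)=\log\int e^xq(t,x)^2\,dx\in[-\infty,\infty).$$

\begin{lemma}\label{limit}
Let $r_i$ be remainders, possibly of different solutions, at scales $\eps_i\to0$. Suppose that each compact $I'\subset I$ consists of late times for large $i$, and that $\limsup_i\sup_{I'}\int_{x>0}Wr_i^2dx<\infty$. Then there is a right-localised solution $q$ such that, along a subsequence,
\begin{equation}\label{conv}
\sup_{I'}\int\min(1,e^{\beta x})(r_i-q)^2dx\to0\qquad\text{for all such $I'$ and all }\beta\in(0,\alpha].
\end{equation}
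\end{lemma}
\begin{proof}
Lemma \ref{behind} gives local bounds, and equicontinuity in $L^2_{\rm loc}(I\times\R)$ under translations in $x$. Equation \eqref{v1} shows that $\la r_i(t),f\ra$ is equicontinuous for $f\in C_c^\infty(\R)$. A subsequence therefore converges to a weak solution $q$ of \eqref{kdv}, strongly in $L^2_{\rm loc}(I\times\R)$ and weakly in $x$ locally uniformly in $t$. The tails in \eqref{conv} are uniformly small, on the right by hypothesis and on the left by the bound for $y_{\beta/2}$. By Fatou's lemma $e^{\beta x}q\in L^\infty_{\rm loc}(I,L^2)$ for $0<\beta\le\frac12$.

The function $f=e^{\beta x}q$ solves
$$f_t+(\partial_x-\beta)^3f=-(\partial_x-\beta)(e^{\beta x/2}q)^2,\qquad\text{where }\re(ik-\beta)^3=3\beta k^2-\beta^3 .$$
Duhamel's formula gains any number of derivatives less than two. Using $L^1\subset H^{-0.6}$ and $H^{0.3}\subset L^4$, we obtain local bounds for $f$ in $H^{0.3}$, then in $H^{0.9}$, and then in every $H^s$. Thus $q$ is right-localised.

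Finally let $t_i\to t\in I$. For almost every $t_1<t$ we may assume that $r_i(t_1)$ converges strongly. Lemmata \ref{basic} and \ref{behind} then give
$$\limsup_i\int\psi(x-t_i)r_i(t_i)^2dx\le\int\psi(x-t_1)q(t_1)^2dx+C(t-t_1).$$
Letting $t_1\nearrow t$ shows that the weak convergence $r_i(t_i)\rightharpoonup q(t)$ is strong in the weighted norm. This is \eqref{conv}.
\end{proof}

\section{Rigidity for the Korteweg--de Vries equation}\label{sec:kdv}

In this section $q$ is right-localised, $Q=q/3$, and $H(t)=-\partial_x^2-Q(t)$ acts on $C_c^\infty(\R)$. The function $q$ need not be bounded as $x\to-\infty$.

\begin{theorem}[Rigidity]\label{rigidity}\hspace{1em}
\begin{itemize}
\item[(i)] Suppose that $[t_0,\infty)\subset I$ and $X(t)\le C+c_+t$ for $t\ge t_0$, where $c_+>0$. Then $H(t_0)\ge-\frac14c_+$.
\item[(ii)] Suppose that $I=\R$ and $X(t)\le C+\max(c_-t,c_+t)$, where $\frac12\le c_-\le c_+$. Then
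$$q\ge0,\qquad c_-q\le q_{xx}+q^2\le c_+q .$$
\end{itemize}
\end{theorem}

Equation \eqref{kdv} is the compatibility condition for the Lax pair
\begin{equation}\label{lax}
\varphi_{xx}=(\kappa^2-Q)\varphi,\qquad\varphi_t=Q_x\varphi-(4\kappa^2+2Q)\varphi_x .
\end{equation}
A solution of the first equation at one time thus extends uniquely to a solution of \eqref{lax} on $I\times\R$. Wronskians of solutions are constant.

For $\re\kappa>-\frac18$ the Jost solution is $f=e^{-\kappa x+4\kappa^3t}m$, where
$$m(x)=1-\int_x^\infty\frac{1-e^{-2\kappa(y-x)}}{2\kappa}Q(y)m(y)\,dy .$$
Iteration shows that, for fixed $(t,x)$, the function $m$ is analytic and bounded in $\kappa$ and tends to $1$ as $|\kappa|\to\infty$. It also gives
\begin{equation}\label{jost}
|m-1|+|m_x|\le Ce^{(X(t)-x)/2},\qquad x\ge X(t).
\end{equation}
The function $f$ satisfies both equations \eqref{lax}. Indeed its defect in the second solves the first and is $o(e^{-\kappa x})$ as $x\to\infty$. The defect therefore vanishes for $\re\kappa>0$, and by analyticity for all $\kappa$.

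For $\kappa^2\notin\R$ put $N[\varphi]=\im(\bar\varphi\varphi_x)/\im\kappa^2$, so that $N[\varphi]_x=|\varphi|^2$. The following lemma takes the place of a boundary condition at $-\infty$.

\begin{lemma}\label{weyl}
If $\varphi$ solves \eqref{lax} and $N[\varphi]\ge0$ on $\R$ at time $t_0$, then the same holds at all later times.
\end{lemma}
\begin{proof}
Write $N=N[\varphi]$, $\varrho=|\varphi|^2$ and $c=6\re\kappa^2$. A direct calculation gives
$$N_t=-(\varrho_{xx}-6|\varphi_x|^2+c\varrho),\qquad\varrho_t=N_{tx}.$$
With $s=x+\ell-ct$ one has the identity
$$s^4(\varrho_{xx}-6|\varphi_x|^2)=(s^4\varrho_x+8s^3\varrho)_x-6|s^2\varphi_x+2s\varphi|^2 .$$
For large $\ell$, and locally uniformly in $t$, it follows that
$$\frac d{dt}\int_{x<0}s_+^5\varrho\,dx=s^5N_t\big|_{x=0}+5\int_{x<0}s_+^4(\varrho_{xx}-6|\varphi_x|^2)\,dx\le\ell^5N_t(t,0)+O(\ell^4).$$
Integrate in time, divide by $\ell^5$ and let $\ell\to\infty$. The result is that $\inf_xN(t,x)=N(t,0)-\int_{x<0}\varrho\,dx$ is at least its value at $t_0$.
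\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
(i) Choose a self-adjoint extension of $H(t_0)$. For $\re\kappa>0$ and $\im\kappa\ne0$, the kernel of $(H(t_0)+\kappa^2)^{-1}$ is $\varphi(\min(x,y))f(\max(x,y))$. Here $f\varphi_x-f_x\varphi=1$ and $N[\varphi]=\int_{-\infty}^x|\varphi|^2\ge0$. Extend $\varphi$ by \eqref{lax} and put $g=f\varphi$. Where $g\ne0$,
$$\frac{\im(1/g)}{\im\kappa^2}=\frac{N[\varphi]}{|\varphi|^2}+\frac1{|f|^2}\int_x^\infty|f|^2\,dy .$$
Lemma \ref{weyl} and \eqref{jost} therefore give $|g|\le C_\kappa$ for $t\ge t_0$ and $x\ge X(t)+C$.

The quotient $h=\varphi/f=g/f^2$ satisfies $h_x=f^{-2}$ and $h_t=-(4\kappa^2+2Q)f^{-2}$. Let $\kappa$ lie in a small disc about a real number $\kappa_1>\frac12\sqrt{c_+}$, and let $y$ range over a unit interval far to the right. On the lines $x=y+c_+t$,
$$|f|^{-2}\le Ce^{t\re(2c_+\kappa-8\kappa^3)},$$
which decays exponentially. Thus $h\to0$ along these lines, and
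\begin{equation}\label{hformula}
\int h(t_0,y+c_+t_0)\,dy=\int_{t_0}^\infty\!\!\int\frac{4\kappa^2+2Q-c_+}{f^2}(t,y+c_+t)\,dy\,dt .
\end{equation}
The right-hand side is analytic in the whole disc. Since $h_x=f^{-2}$, the function $\varphi(t_0,\cdot)$ also extends analytically to the disc, and hence so does the resolvent kernel. By Stone's formula $-\kappa_1^2$ is not in the spectrum.

(ii) By (i), each $H(t)$ is bounded below. It is therefore essentially self-adjoint, since a semibounded Schr\"odinger operator with continuous potential is in the limit-point case at $\pm\infty$ (Hartman \cite{Har}). The solution which is square integrable at $-\infty$ is thus unique up to a factor. Applying Lemma \ref{weyl} from arbitrarily early times, we find that $N[\varphi]\ge0$ for all $t\in\R$.

We can now repeat the argument on the lines $x=y+c_-t$ with $t\to-\infty$, for $0<\kappa_1<\frac12\sqrt{c_-}$. It shows that the negative spectrum lies in $[-\frac14c_+,-\frac14c_-]$. Suppose in addition that $\kappa_1<\frac18$. Then $f(-\kappa)/(2\kappa f(\kappa))$ has the same derivatives as $h$, and it also tends to zero on these lines. The two functions coincide, and by analytic continuation
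\begin{equation}\label{reflectionless}
G:=2\kappa g=m(\kappa)m(-\kappa),\qquad0<\re\kappa<\tfrac18 .
\end{equation}

Fix $(t,x)$. The spectral theorem gives $g=\int(\lambda+\kappa^2)^{-1}d\sigma(\lambda)$ for a measure $\sigma\ge0$ with $\int(1+|\lambda|)^{-1}d\sigma<\infty$. Writing $s=\sqrt{-\lambda}$ for $\lambda<0$, we have
$$G-\int_{\lambda<0}\frac{2s\,d\sigma}{\kappa^2-s^2}=\int_{\lambda<0}\frac{2\,d\sigma}{\kappa+s}+\int_{\lambda\ge0}\frac{2\kappa\,d\sigma}{\lambda+\kappa^2}.$$
The right-hand side is analytic for $\re\kappa>0$ and polynomially bounded for $\re\kappa\ge\frac1{10}$. By \eqref{reflectionless}, the left-hand side extends to an even analytic function on $|\re\kappa|<\frac18$ which tends to $1$ at infinity. Together they define an even entire function of polynomial growth, which must equal $1$. Hence $G=1+G_1\kappa^{-2}+G_2\kappa^{-4}+\cdots$ for large $\kappa$, where
$$G_1=\int_{\lambda<0}2s\,d\sigma\ge0,\qquad\tfrac14c_-G_1\le G_2\le\tfrac14c_+G_1 .$$
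Both coefficients vanish as $x\to\infty$, because $G\to1$ for small real $\kappa$. As a product of two solutions of the first equation in \eqref{lax}, $G$ satisfies $G_{xxx}+4(Q-\kappa^2)G_x+2Q_xG=0$. Comparing coefficients gives $G_1=\frac12Q$ and $G_2=\frac18(Q_{xx}+3Q^2)$, which completes the proof.
\end{proof}

From now on $\|v\|_*^2=\int\min(1,e^{x/20})v^2dx$.

\begin{corollary}\label{close}
There is a function $\varpi(\gamma)\ge\gamma$, tending to zero as $\gamma\searrow0$, with the following property. Suppose that $q$ satisfies the hypotheses of Theorem \ref{rigidity}(ii) with $c_-=1-\gamma\ge\frac34$ and $c_+=1$, and that $q(t)\ne0$. Then $\|q(t,\cdot+x_0)-S\|_*\le\varpi(\gamma)$ for some $x_0$. If $\gamma=0$, then $q$ is a translate of $S(x-t)$.
\end{corollary}
\begin{proof}
Testing $q^2\le q-q_{xx}$ with the fourth power of a cut-off gives $\int_x^{x+1}q^2\le C$. Since $|q_{xx}|\le q+q^2$, we obtain a universal bound for $q(t)$ in $W^{2,\infty}(\R)$.

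Where $q\le\frac12$ one has $q_{xx}\ge\frac14q$. A bounded convex function on $\R$ is constant, so $q(t)$ attains the value $\frac12$. Translate the last point at which it does so to the origin. The maximum principle gives $q\le\frac12e^{-x/2}$ for $x\ge0$. As $\gamma\to0$, such functions converge locally uniformly to the solution of $q''+q^2=q$ with these properties, which is a translate of $S$. Dominated convergence gives convergence in $\|\cdot\|_*$. If $\gamma=0$, then $q_{xx}+q^2=q$ and $q_t=-q_x$.
\end{proof}

\section{The leading wave}\label{sec:leading}

\subsection*{Modulation}

Let $r$ be the remainder of a train $b$ at scale $\eps$. Fix an odd function $\zeta\in C_c^\infty(\R)$ with $\la S',\zeta\ra=1$, and consider the decomposition
\begin{equation}\label{decomp}
r(t,x+z)=\phi_c(x)+v(t,x),\qquad\la v,\phi_c\ra=\la v,\zeta\ra=0 .
\end{equation}
Suppose that $\|r(t,\cdot+z_0)-S\|_*\le\delta'$ with $\delta'$ small. Since $\la S,\tilde S\ra=\frac92$, the implicit-function theorem gives a solution $(c,z)$ of \eqref{decomp} which is unique in a fixed neighbourhood of $(1,z_0)$. It is locally Lipschitz in $t$ by \eqref{v1}, and for small $\eps$
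\begin{equation}\label{ift}
|c-1|+|z-z_0|+\|v\|_*\le C\delta' .
\end{equation}
We say that $r$ has a \emph{leading wave} on an interval $I$ if \eqref{decomp} holds there with continuous $(c,z)$ and
$$|c-1|+\|v\|_*\le\delta .$$
The small constant $\delta\le\delta_0^{1/2}$ is fixed in Proposition \ref{acceleration}.

We write $\phi$ for $\phi_c$ and express all functions in the frame centred at $z$. Take $\beta=\alpha$ in the weights, and set
$$w=\theta v,\qquad F=\int\phi v^2dx,\qquad\tilde E=\int\big\{(b+|b_x|)(r^2+\phi^2)+|R_b|(|r|+\phi)\big\}\,dx .$$
The function $v$ is the difference between $u$ and $b+\phi$, and
\begin{equation}\label{Rnew}
R_{b+\phi}=R_b+2(b\phi)_x+\dot c\,\partial_c\phi-(\dot z-c)\phi' .
\end{equation}
For a smooth test function $G$ with $|G|+|G'|\le C\phi$, equation \eqref{v1} gives
\begin{equation}\label{test}
\frac d{dt}\la v,G\ra=\la v,(2\phi-\M-\dot z)G'\ra+\la v^2,G'\ra+\la(\dot z-c)\phi'-\dot c\,\partial_c\phi,G\ra+O(\tilde E).
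\end{equation}
Taking $G=\zeta$, we find that
\begin{equation}\label{zdot}
|\dot z-c|\le C\big(\min(\delta,\|w\|)+\tilde E\big).
\end{equation}
Differentiating $\la v,\phi\ra=0$ and using $(c+\M-2\phi)\phi'=0$ gives
$$\dot c\,\la\phi-v,\partial_c\phi\ra=\int\phi'v^2dx-(\dot z-c)\la v,\phi'\ra+O(\tilde E).$$
The essential point is the sign of $\phi'$ behind the wave. By \eqref{tails} we have $\phi'\ge\frac12\phi-C\theta^2$, so that
\begin{equation}\label{cdot}
\dot c\ge C^{-1}F-C(\|w\|^2+\tilde E),\qquad|\dot c|\le C\big(F+\min(\delta,\|w\|)^2+\tilde E\big).
\end{equation}
The constants in \eqref{zdot} and \eqref{cdot} do not depend on $A$.

\begin{lemma}\label{background}
For a given train and scale, and all sufficiently large $\tau$, every leading wave on an interval $I\subset[\tau,\infty)$ satisfies
$$\sup_I\big(\tilde E+\|(b\phi)_x\|_\infty\big)+\int_I\tilde E\,dt\le\eps .$$
If $I$ is unbounded, then $\tilde E\to0$ and $x_j-z\to\infty$ for each $j$.
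\end{lemma}
\begin{proof}
Here constants may depend on the train and on $\eps$. By \eqref{Rb}, $\tilde E\le C(\mathfrak e+\sum_j\int b_j\phi^2)$. Let $\lambda_j$ be the decay rate of $b_j$ at scale $\eps$, and let $d_j=x_j-z$. The remainder has momentum at least $1$ within unit distance of $z$, so \eqref{tails} gives
$$e^{-\lambda_j|d_j|}\le C\int b_jr^2dx\le C\mathfrak e .$$
As $\tau\to\infty$, therefore, $|d_j|\to\infty$ uniformly on $I$, and $d_j>0$ by (T1). This proves the pointwise assertions. In particular $\dot z$ is close to $1$.

If the limiting scaled speed of $b_j$ is at most $2$, then $\lambda_j<\frac32$ and $\int b_j\phi^2\le Ce^{-\lambda_jd_j}\le C\mathfrak e$. Otherwise $\int b_j\phi^2\le Ce^{-d_j}$ and $\dot d_j\ge\frac12$. In both cases the integral over $I$ tends to zero as $\tau\to\infty$.
\end{proof}

We include the estimate of Lemma \ref{background} in the definition of a late time. It is trivial for the empty train.

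\subsection*{Acceleration}

\begin{proposition}\label{acceleration}
There exist $\delta>0$ and $C_2>0$ such that the following hold for small $\eps$, whenever $r$ has a leading wave on an interval $I$ of late times.
\begin{itemize}
\item[(i)] For regular $t_1\in I$ and all later $t_2\in I$,
$$\int_{t_1}^{t_2}\big(F+|\dot c|+|\dot z-c|^2\big)\,dt\le C_2\big(c(t_2)-c(t_1)\big)+C\Delta,\qquad\Delta:=\|v(t_1)\|_*^2+\eps .$$
\item[(ii)] If $I$ is unbounded, then $b+\phi_c(\cdot-z)$ is a train.
\end{itemize}
\end{proposition}
\begin{proof}
(i) All time integrals are over $[t_1,t_2]$. We choose $A$ large first, and then $\delta$ and $\eps$ small. By \eqref{zdot} and \eqref{cdot} it suffices to prove that
\begin{equation}\label{goal}
\int\|w\|^2dt\le\eta\int F\,dt+C\Delta
\end{equation}
for a prescribed small $\eta>0$.

Apply Lemma \ref{basic} to $b+\phi$. We have $\phi\ge C^{-1}e^{1.05x}$ for $x<0$, and $\alpha=1.05+\frac1{20}$. The Cauchy--Schwarz inequality therefore gives
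\begin{equation}\label{source}
\Big(\int_{x<0}\theta v^2dx\Big)^2\le C\delta^2F,\qquad\Big(\int_{x>0}\theta v^2dx\Big)^2\le\delta^2\|w\|^2 .
\end{equation}
Put $\ell=\|e^{-|x|/8}w\|$. Uniformly in $A$ one has $\psi\phi\le Ce^{-|x|/4}\min(\theta,\theta^2)$. By \eqref{Rnew}, the last integral in \eqref{master} is at most
$$C\ell^2+C|\dot z-c|\ell+C_A(\delta|\dot c|+\tilde E).$$
Using \eqref{zdot} and \eqref{cdot}, we obtain
$$\int\|w\|_\eps^2\,dt\le C_A\Delta+C_A\delta\int F\,dt+C_1\int\ell^2dt,$$
with $C_1$ independent of $A$. Multiplication by $e^{-|x|/8}$ is compact on functions with wavenumbers in a fixed bounded set. Hence there are finitely many $g_j\in C_c^\infty(\R)$, independent of large $A$ and small $\eps$, such that
$$C_1\ell^2\le\tfrac12\|w\|_\eps^2+\sum_j\la v,g_j\ra^2 .$$
Thus \eqref{goal} follows once we show, for each $g\in C_c^\infty(\R)$ and $\eta\in(0,1)$, that the parameters can be chosen so that
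\begin{equation}\label{claim}
\int\la v,g\ra^2dt\le C_g\eta\int(\|w\|^2+F)\,dt+C_{g,\eta}\Delta .
\end{equation}

Let $\mathcal A=\partial_x(1-\partial_x^2-2S)$ and $0<a<3^{-1/2}$. Pego \& Weinstein proved that the semigroup $e^{s\mathcal A}$ on $L^2(e^{2ax}dx)$ decays exponentially on a closed invariant complement of the invariant subspace spanned by $S'$ and $\tilde S$ (see \cite{PW}, or the statement in \cite[\S2]{MT}). We take $a=\alpha/2$ and write $\|G\|_-=\|e^{-ax}G\|$.

Choose $a_1,a_2$ so that $G_0=g-a_1\zeta-a_2S$ is orthogonal to $S'$ and $\tilde S$. By duality, $e^{s\mathcal A^*}G_0$ remains orthogonal to $S'$ and tends to zero in $\|\cdot\|_-$. Its $x$-derivatives are continuous in $s$ in this norm. Choose $s_0\ge1$ large, and then let $G(s)=\chi e^{s\mathcal A^*}G_0$ for a sufficiently wide cut-off $\chi(x)$. We can arrange that
$$\|G(s)\|_-\le C_g,\qquad\|G(s_0)\|_-\le\eta,\qquad\|\mathcal A^*G-\partial_sG\|_-+|\la S',G\ra|\le\eta/s_0\quad(0\le s\le s_0).$$
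Take $A$ beyond the support of $\chi$. Then $|\la v,f\ra|\le\|w\|\|f\|_-$ for all $f$ supported there. For small $\delta$ and $\eps$, formulae \eqref{test}--\eqref{cdot} give
$$\Big|\frac d{dt}\la v,G\ra-\la v,\partial_sG\ra\Big|\le\frac{C\eta}{s_0}\|w\|+C_{g,\eta}(F+\tilde E).$$
Multiply by $2\la v,G\ra$, whose modulus is at most $\min(C_g\|w\|,C_{g,\eta}\delta)$, and integrate in $s$. The result is
$$\frac d{dt}\int_0^{s_0}\la v,G(s)\ra^2ds\le-\la v,G(0)\ra^2+C_g\eta(\|w\|^2+F)+\tilde E .$$
By \eqref{decomp}, $\la v,G(0)\ra=\la v,g\ra-a_2\la v,\chi S-\phi\ra=\la v,g\ra+O(\eta\|w\|)$. Integration in time proves \eqref{claim}.

(ii) By (i), the functions $F$, $\dot c$ and $|\dot z-c|^2$ are integrable. Hence $c$ converges, and $E_{b+\phi}$ is integrable by \eqref{Rnew}. Apply Lemma \ref{decay} to $b+\phi$, with $A=0$ and $\Gamma=z$. The initial term tends to zero as $t\to\infty$, because $z(t)-\frac12t\to\infty$. In view of \eqref{source},
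$$\limsup_{t\to\infty}\int\min(1,e^{\alpha x})v^2dx\le C\int_{t_1}^\infty(F+E_{b+\phi})\,dt .$$
Since $t_1$ is arbitrarily large, the left-hand side is zero. Together with $\|v\|_*\le\delta$ this implies that $F$ and $\|w\|$ tend to zero, and hence so do $\dot c$ and $\dot z-c$. The remaining parts of (T1) and (T2) follow from Lemma \ref{background}.
\end{proof}

\section{Extraction of the solitary waves}\label{sec:extraction}

\subsection*{The critical scale}

Fix $\eta_0=1/(2C_0)$ and a parameter $T\ge4$. From now on $Y$ refers to the remainder $r$ of a train. A \emph{crossing} at scale $\eps$ after time $\tau$ consists of a line $x=z_0+t$ and a time $t_1\ge\tau+T$ such that, at that scale,
$$Y(t,z_0+t)\le\eta_0\ \text{ for all }t\in[t_1-T,t_1],\qquad Y(t,z_0+t)>1\ \text{ for some }t>t_1 .$$
The triple $(r,\eps,\tau)$ is \emph{critical} if $\tau$ is late at scale $\eps$, there is a crossing at scale $\eps$ after $\tau$, and there is none after $\tau$ at the scales $\eps+j\eps^2$ for integers $1\le j\le1/\eps$. Criticality imposes a speed limit on the front.

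\begin{lemma}\label{speed}
Consider critical triples $(r_i,\eps_i,\tau_i)$ with parameters $T_i$, where $\eps_i\to0$ and $\eps_iT_i\le\frac13$. Let $0\le\gamma\le\frac14$, with $\gamma T_i$ bounded. Suppose that, after translation,
$$Y_i(t,(1-\gamma)t)\le C_1\quad\text{for }t\in[-s_i,0],\qquad\text{where }\tau_i\le-s_i\le-T_i\text{ and }s_i\to s_\infty\le\infty .$$
Then $\limsup_i\sup_{I'}Y_i(t,t)\le C$ for each compact $I'\subset[0,\infty)$, with $C$ independent of $I'$. A subsequence converges on $(-s_\infty,\infty)$, in the sense of \eqref{conv}, to a right-localised solution with
$$X(t)\le C+\max(t,(1-\gamma)t),\qquad t\ge2-s_\infty .$$
\end{lemma}
\begin{proof}
Drop the index $i$. We have $Y(t,t)\le C_1'$ on $[-T,0]$. Fix an integer $j\ge1$ with $C_1'e^{-\alpha j/2}\le\eta_0$, and put $\varrho=1+j\eps\le2$. Written in the variables of scale $\eps$, the functional $Y$ of scale $\varrho\eps$ is
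$$Y'(t,z)=\varrho^{-3}\int\exp\Big(\alpha\min\Big(\varrho(x-z),\frac1\eps-\frac j\varrho\Big)\Big)r^2dx,$$
and lines of unit speed at that scale have speed $\varrho^2$. Considering $x\le1/\eps$ and $x\ge1/\eps$ separately, one finds that
$$\min\Big(\varrho(x-2j),\frac1\eps-\frac j\varrho\Big)\le\min\Big(x,\frac1\eps\Big)-\frac j2 .$$
The line $z(t)=3j+\varrho^2t$ satisfies $z(t)\ge t+2j$ on $[-T,0]$. Hence $Y'(t,z(t))\le\eta_0$ there. There is no crossing at scale $\varrho\eps$, so $Y'(t,z(t))\le1$ for all $t\ge0$. It follows that
$$\int_{x>z(t)}W(x-z(t))r^2dx\le8e^{\alpha j},\qquad t\ge0 .$$
Now $z(t)\to3j+t$ locally uniformly as $\eps\to0$. Lemma \ref{behind} controls the region behind the lines, and Lemma \ref{limit} gives the limit. The bound for $X$ follows from Fatou's lemma and the bounds for $Y$ and $y_1$.
\end{proof}

\begin{proposition}\label{extract}
There exist $T$ and $\eps_\star$ such that, for every critical triple with $\eps\le\eps_\star$, the remainder has a leading wave on an unbounded interval of late times.
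\end{proposition}
\begin{proof}
Let $\gamma>0$ be a small constant, to be chosen in terms of $\delta$. For each critical triple choose a crossing, and let $t_2$ be the infimum of the times $t>t_1$ with $Y(t,z_0+t)>1$. Translate $(t_2,z_0+t_2)$ to the origin. Then $Y(t,t)\le1$ on $[t_1-T,0]$, while $Y(t,t)>1$ at some $t\in[0,1]$.

\emph{Step 1. There is a $T$ such that, for small $\eps$,}
\begin{equation}\label{step1}
\la r(0),S(\cdot-x_0)\ra\ge6-\gamma\quad\text{for some }|x_0|\le T .
\end{equation}
Otherwise there are counterexamples with $T_i\to\infty$ and $\eps_iT_i\le\frac13$. By Lemma \ref{speed} they have a limit $q$ on $\R$ with $X(t)\le C+t$. By Corollary \ref{close}, either $q=S(x-t-x_0)$ or $q=0$. The first case contradicts the failure of \eqref{step1}, because $\|S\|^2=6$.

In the second case apply Lemma \ref{decay} from a regular time in $[t_1-1,t_1]$, with $\Gamma(s)=s+C$ and $C$ large. The function $P$ is uniformly bounded on $[t_1-1,1]$ by Lemma \ref{behind}, and it tends to zero locally uniformly. Hence
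$$\limsup_i\sup_{[0,1]}Y_i(t,t)\le C_0\eta_0=\tfrac12,$$
which is again a contradiction.

Fix this $T$. Suppose that the proposition fails for a sequence of critical triples with $\eps_i\to0$. In the remaining steps $C'$ denotes constants which may depend on $\gamma$, $T$ and the sequence.

\emph{Step 2. A leading wave forms.} Lemma \ref{speed} gives a limit $q$ on $(-T,\infty)$ which satisfies \eqref{step1}. The Rayleigh quotient of $H(0)$ at $\sech\frac12(x-x_0)$ is
$$\tfrac14\big(\tfrac13-\tfrac29\la q(0),S(\cdot-x_0)\ra\big)<-\tfrac14(1-\gamma).$$
By Theorem \ref{rigidity}(i), $X(t)-(1-\gamma)t$ is not bounded above for $t\ge0$. We can therefore choose $s_j\to\infty$ such that
$$X(s)\le X(s_j)-(1-\gamma)(s_j-s),\qquad0\le s\le s_j .$$
Let $\Gamma_j(s)$ be the right-hand side plus $\log(2/\delta_0)$. For fixed $j$ and large $i$, the momentum of $r_i$ in $x>\Gamma_j(s)$ is at most $\delta_0$ for $0\le s\le s_j$. Lemma \ref{behind} bounds $P$ on $[1,s_j-1]$, uniformly in $j$. Lemma \ref{decay}, started at a regular time in $[1,2]$, then gives
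$$Y_i(t,\Gamma_j(t))\le C',\qquad2\le t\le s_j-1,$$
with $C'$ independent of $j$. Here the initial term is bounded by Lemma \ref{speed}, because $\Gamma_j\ge X(0)$.

By Lemmata \ref{speed} and \ref{behind} and Fatou's lemma, $\int e^{\beta(x-X(s_j))}q(s_j)^2dx\le C'$ for $\beta=\frac12$ and $\beta=\alpha$. For $\beta=1$ this integral equals $1$. Thus $q(s_j)$ has a fixed amount of momentum within a fixed distance of $X(s_j)$.

Choose $i=i(j)$ sufficiently large, translate $(s_j-1,\Gamma_j(s_j-1))$ to the origin, and relabel. Lemma \ref{speed} gives a limit $\tilde q$ on $\R$ which satisfies the hypotheses of Corollary \ref{close}, with $\tilde q(1)\ne0$. By \eqref{conv} and \eqref{ift}, for large $i$ the remainder $r_i$ has a leading wave near $t=1$. Moving the origin of time to a regular time near $1$, we have
\begin{equation}\label{entry}
|c(0)-1|+\|v(0)\|_*\le C\varpi(\gamma),\qquad Y_i(0,z(0))\le C' .
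\end{equation}

\emph{Step 3. The leading wave persists.} Let $t_i^*$ be the supremum of the times up to which it can be continued. By assumption $t_i^*<\infty$. Proposition \ref{acceleration}(i) and \eqref{entry} give $c(t)\ge1-C\varpi(\gamma)$ and $\int|\dot z-c|^2dt\le C$ on $[0,t_i^*)$. With $\gamma'=C\varpi(\gamma)$ it follows that
$$z(t)-z(s)\ge(1-\gamma')(t-s)-C',\qquad0\le s\le t\le t_i^* .$$
Lemma \ref{decay}, with $\Gamma=z$ and $P\le\delta^2$, shows that $Y_i(t,z(t))\le C'$ on this interval.

Translate $(t_i^*,z(t_i^*))$ to the origin and pass to a subsequence. If $t_i^*$ is bounded, the remainders converge to a translate of $\tilde q$. If $t_i^*\to\infty$, Lemma \ref{speed} applies with $\gamma'$. In both cases the limit $q^*$ is defined on $\R$ and satisfies the hypotheses of Corollary \ref{close} with $\gamma'$. Moreover $\|q^*(0)-S\|_*\le C\delta$, so that $q^*(0)\ne0$. Hence
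$$\|q^*(0,\cdot+x_0)-S\|_*\le\varpi(\gamma')$$
for some $x_0$. Comparing these two estimates, in the norm centred at $\max(0,x_0)$, gives $|x_0|\le C\delta$.

By \eqref{conv}, $\|r_i(t,\cdot+x_0)-S\|_*\le2\varpi(\gamma')$ for large $i$ and all $t$ in a fixed neighbourhood of $0$. By \eqref{ift} and local uniqueness, the decomposition \eqref{decomp} continues through this neighbourhood, with $|c-1|+\|v\|_*\le C\varpi(\gamma')$. The constants $C$ do not depend on $\gamma$, so we may choose $\gamma$ at the outset to make this bound less than $\delta$. This contradicts the definition of $t_i^*$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

Fix $T$ and $\eps_\star$ as above, decreasing $\eps_\star$ so that the preceding results apply up to the scale $2\eps_\star$. Choose $a_\star$ so small that $n\le\delta_0$ at all scales in $[\eps_\star,2\eps_\star]$ whenever $\sup_x\|r\|_{L^2(x,x+1)}\le2a_\star$ in the original variables. Given a train, call a scale $\eps\le2\eps_\star$ \emph{active} if there are crossings at that scale after every time. We need two facts.

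\smallskip
(a) \emph{No scale in $[\eps_\star,2\eps_\star]$ is active.} By \eqref{bessel} the second part of Lemma \ref{decay} applies at large times. It gives $Y(t,z_0+t)\le C_0\eta_0+C\eps<1$ along any prospective crossing.

\smallskip
(b) \emph{If $\limsup_{t\to\infty}\int_{x>\sigma t}r^2dx=m>0$ in the original variables, then each $\eps\le2\eps_\star$ with $\eps^2<6(\sigma-1)$ and $\eps^3<36m$ is active.} Given a large time $t_1$, by \eqref{tight} we can choose $z_0$ so large that the first condition for a crossing holds. The region $x>\sigma t$ eventually lies ahead of this line, so the second condition holds too.

\smallskip
Start with the empty train. Suppose that a train of length $k$ has an active scale, and let $\bar\eps_k\le\eps_\star$ be the supremum of its active scales. Choose an active $\eps$ with $\eps+\eps^2>\bar\eps_k$. The finitely many scales $\eps+j\eps^2\le2\eps_\star$ are not active, so $(r,\eps,\tau)$ is critical for large $\tau$. Propositions \ref{extract} and \ref{acceleration}(ii) extend the train by a wave for which $\nu_{k+1}-1$ is comparable to $\bar\eps_k^{\,2}$.

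If this process stops, then \eqref{resolution} follows from (b). If it does not, then \eqref{bessel} gives $\nu_k\to1$, and hence $\bar\eps_k\to0$. Fix $\sigma>1$. Waves with $\nu_j<\sigma$ tend to zero in $L^2(\sigma t,\infty)$, so the number $m$ in (b) is the same for all large $k$. If it were positive, one fixed scale would be active for all large $k$, contradicting $\bar\eps_k\to0$. Thus $m=0$, which is \eqref{resolution}. The other assertions follow from (T1), (T2) and \eqref{bessel}.\qed

\section{Consequences of the resolution theory}\label{sec:consequences}

\subsection*{Identification of the waves}

A travelling wave with profile in $H^1(\R)$ is an admissible solution. Applying Theorem \ref{main} to it shows that every supercritical solitary wave in $H^1(\R)$ with small momentum is a translate of some $\Phi_\nu$. For the Whitham equation, the small minimisers found in \cite{EGW} therefore belong to the family appearing in \eqref{resolution}.

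\subsection*{Disturbances of positive mass}

\begin{proof}[Proof of Theorem \ref{emergence}]
Constants may now depend on $u$. We may assume that $u(0)=0$ for $x>0$. Suppose that the sequence $\{\nu_j\}$ is empty, and consider the empty train.

As in (a), there is a time $\tau$ after which no crossing occurs at any scale in $[\eps_\star,2\eps_\star]$. This time is late at every smaller scale. If there were a crossing after $\tau$ at a smaller scale, a scale near the supremum of such scales would give a critical triple, and hence a solitary wave. So there is no crossing after $\tau$ at any scale $\eps\le2\eps_\star$.

Put $T'=T+\frac16\eps_\star^3\tau$. We claim that for $\eps=2^{-j}\eps_\star$ there is a number $z_\eps\in[0,C\log(1/\eps)]$ such that
\begin{equation}\label{front}
\int e^{\alpha(x-z_\eps)}u^\eps(t,x)^2dx\le\eta_0,\qquad0\le t\le T' .
\end{equation}
For $j=0$ this follows from \eqref{tight} and Lemma \ref{decay}, with $\Gamma$ a large constant and $A\to\infty$.

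Suppose that \eqref{front} holds at scale $2\eps$. The absence of crossings gives $Y(t,z_{2\eps}+t)\le1$ at that scale for all $t\ge0$. At scale $\eps$, the hypothesis of Lemma \ref{decay} therefore holds with $\Gamma(s)=\frac12z_{2\eps}+4s+C$. We have $P\le\|u^\eps\|^2\le C\eps^{-3}$. Letting $A\to\infty$ gives
$$\int e^{\alpha(x-z)}u^\eps(t,x)^2dx\le C\eps^{-6}e^{\alpha(z_{2\eps}/2-z)},\qquad0\le t\le T' .$$
We can take $z_\eps=\frac12z_{2\eps}+C\log(1/\eps)$, and the claim follows by induction.

Now let $z=C\log(1/\eps)\ge\max(z_\eps,1)$ and $\zeta(x)=\sech(x/z-2)$. Then $\zeta'\ge\zeta/(2z)$ for $x\le z$, and $|\M\zeta'|\le C\zeta$. Test the equation with $\chi(t)^2\zeta(x)$, where $\chi=(1-t)_+$, and use \eqref{front} in the region $x>z$. We obtain
$$\int\zeta u^\eps(0)\,dx+\frac1{2z}\iint\chi^2\zeta(u^\eps)^2\le C+C\iint\chi\zeta|u^\eps|\le\frac1{2z}\iint\chi^2\zeta(u^\eps)^2+Cz^2 .$$
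The first term equals $6\eps^{-1}(\sech2+o(1))\int u(0)\,dx$. It exceeds $Cz^2$ for small $\eps$, which is a contradiction.

Finally, let $u(0)$ have any size. If $a(u)=0$, then the hypotheses of Theorem \ref{main} hold with $\mu=\|u(0)\|$. A solitary wave then emerges, so that $a(u)>0$.
\end{proof}

\section*{Appendix}

We construct an admissible solution for each $u_0\in L^2(\R)$. Add $\iota u_{xx}$, with $0<\iota\le1$, to the right-hand side of \eqref{eq}, and mollify $u_0$. The resulting parabolic problem has a global smooth solution with $\|u(t)\|^2+2\iota\int_0^t\|u_x\|^2ds\le\|u_0\|^2$. For a bounded, odd, compactly supported function $k$ of bounded variation,
$$\frac d{dt}\int(k*u)u^2dx=\int\Big\{(k'*u)\big(\tfrac43u^3+B(u)\big)-u^2\,k'*(u^2+Lu)+2\iota(k'*u_x)u^2-2\iota(k*u)u_x^2\Big\}dx .$$
We integrate this identity over $(0,T)$ for two choices of $k$. Space-time norms refer to $(0,T)\times\R$.

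First let $k'=\boldsymbol\delta_0-\frac12\mathbf 1_{[-1,1]}$, where $\boldsymbol\delta_y$ is the Dirac mass at $y$. The leading term is $\frac13u^4$. By \eqref{Bbound}, all the others contribute at most $C_T(1+\|u\|_{L^4}^2)$. Hence $u$ is bounded in $L^4$, uniformly in $\iota$.

Next let $k'=2\boldsymbol\delta_0-\boldsymbol\delta_y-\boldsymbol\delta_{-y}$ with $0<y<1$, and write $Df=f(\cdot+y)-f$. Then $\la k'*f,g\ra=\la Df,Dg\ra$ and $|k*u|\le Cy^{1/2}$. The leading term is now
$$\tfrac43Du\,D(u^3)-(D(u^2))^2=\tfrac13(Du)^4 .$$
Assumption (A1) gives $\|DK\|_{L^1}\le Cy^{1/2}$ and
$$\|DB(u(t))\|_{L^1(\R)}\le C\|u_0\|^2\int_0^\infty|K'(s)|\min(s,y)\,ds\le Cy^{1/2}.$$
Interpolating with the $L^2$-bound for $B(u)$ gives $\|DB(u)\|_{L^{4/3}}\le C_Ty^{1/4}$. It follows that
$$\|Du\|_{L^4}^4\le C_T(y^{1/4}+\iota^{1/2}).$$

The equation bounds $u_t$ in $L^\infty(0,T;H^{-2})$. As $\iota\to0$, a subsequence therefore converges strongly in $L^3_{\rm loc}$, and weakly in $L^2(\R)$ locally uniformly in $t$. By \eqref{Bbound}, $B(u)$ converges in $L^1_{\rm loc}$. We may pass to the limit in the equation and in
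$$(u^2)_t+\big(\tfrac43u^3+B(u)\big)_x\le\iota(u^2)_{xx},$$
and the limit is an admissible solution with initial datum $u_0$.

\end{document}
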